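# Sharp Betti number bounds for irregular connections and wild local systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the de Rham cohomology of an algebraic flat bundle by volumes of divisors built from its generic slopes. This gives, in every dimension, the polynomial form of Hu and Teyssier's cohomological boundedness conjecture, previously known up to dimension two. It also determines the exact growth rate of the best bound. On affine space we obtain the optimal bound for each Betti number, both for flat bundles and for ℓ-adic local systems in positive characteristic.

## 1. Introduction

Let $X$ be a smooth connected complex projective variety of dimension $n\ge1$. Let $D$ be a reduced divisor on $X$, and put $U=X\setminus D$. Let $M=(E,\nabla)$ be an algebraic flat bundle of rank $r$ on $U$. Write
$$h^i(M)=\dim H^i_{\rm dR}(U,M),\qquad h(M)=\sum_i h^i(M).$$

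At the generic point of each component $Z$ of $D$, the bundle has slopes $s_{Z,1}\ge\dots\ge s_{Z,r}\ge0$ (see §2). For $e^f=(\mathcal O,d+df)$, the slope is the order of the pole of $f$. Put
$$S_a=\sum_Z s_{Z,a}Z,\qquad \operatorname{Irr}M=S_1+\dots+S_r .$$

### Previous results

Esnault and Langer expected flat bundles of bounded rank and irregularity to form a bounded family. Motivated by this, Hu and Teyssier [HT1] conjectured a bound for $h(M)$ in terms of $r$ and a divisor $R$ bounding the irregularity. The best results so far are the following.

* On surfaces, $h(M)$ is bounded by a quadratic polynomial in $(R,r)$ that is affine in $r$ [HT1].
* In every dimension, Mochizuki [Mo] proved that the family is bounded and deduced that some bound for $h(M)$ exists. His theorem does not estimate this bound or its growth in $R$ and $r$.
* In characteristic $p$, a lisse $\overline{\mathbb Q}_\ell$-sheaf $\mathcal L$ on $\mathbb A^n$ of rank $r$ and logarithmic conductor $s$ at infinity satisfies $h^i(\mathbb A^n,\mathcal L)\le r\,b_i(s)$ [HT2, Theorem 1.3]. Here $b_i\in\mathbb N[x]$ is defined recursively and is monic of degree $i$. For example, $b_2=x^2+7x+9$.

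For bounds in the special case of exponential sums, see [WZ].

### New results

Fix a very ample divisor $H$. For a $\mathbb Q$-divisor $P$, write
$$\deg P=P\cdot H^{n-1},\qquad \operatorname{vol}P=\limsup_{k\to\infty}\frac{n!\,h^0(X,\lfloor kP\rfloor)}{k^n}.$$
We do not assume that $D$ has normal crossings.

**Theorem A.** For every real $t\ge1$,
$$\sum_{i=0}^{2n}t^{|n-i|}h^i(M)\le\sum_{a=1}^r\operatorname{vol}\bigl(K_X+D+S_a+2(n+t)H\bigr).$$

**Theorem B.** Put $\alpha=\deg(K_X+D+(2n+2)H)$, and let $R$ be an effective divisor supported on $D$.

1. If $\operatorname{Irr}M\le R$, then
$$h(M)\le(\alpha+\deg R)^n+(r-1)\alpha^n.$$
Under the weaker hypothesis $S_1\le R$, we have $h(M)\le r(\alpha+\deg R)^n$.
2. If all slopes are at most $s$, where $s\ge1$, then $h^i(M)\le(\alpha+\deg D)^n\,r\,s^{\min(i,2n-i)}$.
3. For $r\geq 1$, let $\mathfrak b(r,R)$ be the maximum of $h(M)$ over flat bundles of rank at most $r$ with $\operatorname{Irr}M\le R$. Then
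$$\lim_{m\to\infty}\frac{\mathfrak b(r,mR)}{m^n}=\operatorname{vol}R .$$
If the maximum is taken under the hypothesis $S_1\le R$ instead, the limit is $r\operatorname{vol}R$.

The first bound in (1) is a polynomial of degree $n$ that is affine in $r$. It therefore extends the surface theorem of [HT1] to all dimensions.

Write $x_+=\max(x,0)$.

**Theorem C.** Let $M$ be a flat bundle on $\mathbb A^n_{\mathbb C}$, with slopes $s_1,\dots,s_r$ along the hyperplane at infinity. For every $t>0$,
$$\sum_{i=0}^n t^{n-i}h^i(M)\le\sum_{a=1}^r\max(t,s_a-1)^n. \tag{1}$$
Moreover, for $1\le i\le n$,
$$h^i(M)\le\sum_{a=1}^r(s_a-1)_+^i. \tag{2}$$
For every $i$ and every list of nonnegative integer slopes, equality in (2) is attained.

**Theorem D.** Let $k$ be algebraically closed of characteristic $p>0$, and let $\ell\ne p$. Let $\mathcal L$ be a lisse $\overline{\mathbb Q}_\ell$-sheaf on $\mathbb A^n_k$ of rank $r$. Let $s$ be its logarithmic conductor, that is, its highest logarithmic slope along the hyperplane at infinity. Then
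$$h^i(\mathbb A^n_k,\mathcal L)\le r\,(s-1)_+^i\qquad(1\le i\le n).$$
Equality is attained for every $r$, every $i$, and every positive integer $s$ prime to $p$.

### Method

The starting point is the idea behind the formal reduction of Pfaffian systems by Barkatou, Maddah and Abbas [BMA]. Integrability forces a suitable reduction of one equation to be compatible with the others, so the formal invariants can be read from an ordinary differential system.

We apply this idea at the generic point of each polar divisor. There the transversal equation controls how fast poles grow under differentiation in *every* direction. Counting sections, in the manner of Bernstein [Be], turns this into a global bound. No resolution of turning points is needed.

Theorems A–C are independent of [HT1] and [Mo]. Theorem D uses the bound of [HT2] as an input and sharpens it by means of Artin–Schreier covers.

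## 2. One equation controls all directions

Let $V$ be the generic fibre of $E$, and fix a component $Z$ of $D$. Choose a uniformizer $x$ of $\mathcal O_{X,Z}$, and elements $y_2,\dots,y_n$ whose residues form a transcendence basis of $\mathbb C(Z)$. The derivations
$$\delta_1=x\partial_x,\qquad \delta_j=\partial_{y_j}\quad(j\ge2)$$
commute. The completion of $\mathbb C(X)$ at $Z$ is $\kappa((x))$, with $\kappa$ finite over $\mathbb C(y_2,\dots,y_n)$.

Apply the Turrittin–Levelt theorem [Le] to the ordinary operator $\nabla_{\delta_1}$. It gives a finite extension $\widehat K=\kappa'((\tau))$, with $\tau^e=x$, and a basis $e_1,\dots,e_r$ of $V\otimes\widehat K$ in which this operator has matrix
$$\Gamma_1=\bigoplus_\varphi\bigl(\delta_1(\varphi)I+C_\varphi\bigr).$$
The $\varphi\in\tau^{-1}\kappa'[\tau^{-1}]$ are distinct, and each $C_\varphi$ has entries and eigenvalues in $\kappa'$. After shearing by powers of $\tau$, no two eigenvalues of one $C_\varphi$ differ by a nonzero element of $\frac1e\mathbb Z$.

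Write $\operatorname{pol}f=-\operatorname{ord}f$, normalized by $\operatorname{ord}x=1$. A basis vector in the block $\varphi$ has *slope* $\max(0,\operatorname{pol}\varphi)$. We order the basis by decreasing slope, so that $e_a$ has slope $s_{Z,a}$. For $v=\sum c_ae_a$ and a slope $\sigma$, put
$$\nu_{Z,\sigma}(v)=\max\{\operatorname{pol}c_a:\ s_{Z,a}=\sigma\}.$$

The next lemma is the compatibility statement we need. It is classical in substance (compare [EL]), and we include the proof.

**Lemma 1.** If $\theta=\sum f_j\delta_j$ with $\operatorname{pol}f_j\le m$ for all $j$, then
$$\nu_{Z,\sigma}(\nabla_\theta v)\le\nu_{Z,\sigma}(v)+\sigma+m .$$

*Proof.* Fix $j\ge2$ and let $\Gamma$ be the matrix of $\nabla_{\delta_j}$. Integrability gives
$$\delta_1\Gamma-\delta_j\Gamma_1+[\Gamma_1,\Gamma]=0.$$
For $\varphi\ne\psi$, the corresponding block of this equation is
$$\delta_1(\varphi-\psi)\,\Gamma_{\varphi\psi}+\delta_1\Gamma_{\varphi\psi}+C_\varphi\Gamma_{\varphi\psi}-\Gamma_{\varphi\psi}C_\psi=0 .$$
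If $\Gamma_{\varphi\psi}$ were nonzero, the first term would have larger pole order than all the others. Hence $\Gamma_{\varphi\psi}=0$.

In a diagonal block, write $\Gamma_{\varphi\varphi}-\delta_j(\varphi)I=\sum_l T_l\tau^l$. For $l\ne0$ the equation gives $(l/e+\operatorname{ad}C_\varphi)T_l=0$, so $T_l=0$.

Thus every $\nabla_{\delta_j}$, including $\nabla_{\delta_1}$, has a block diagonal matrix whose blocks are $\delta_j(\varphi)I$ plus a matrix over $\kappa'$. The $\delta_j$ do not increase pole orders, and the lemma follows. ∎

**Lemma 2.** Let $A$ be a $\mathbb Q$-divisor and $c$ a constant. For each component $Z$ of $D$, let $p_Z:\mathbb Q_{\ge0}\to\mathbb Q$ be nondecreasing. Put
$$P_a=A+\sum_Zp_Z(s_{Z,a})Z .$$
Let $W_k\subset V$ be the space of $v\in H^0(U,E(kA))$ such that
$$\nu_{Z,\sigma}(v)\le c+k\bigl(\operatorname{mult}_ZA+p_Z(\sigma)\bigr)\quad\text{for all }Z,\sigma .$$
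As $k\to\infty$ through multiples of a common denominator of $A$ and the $P_a$,
$$\dim W_k\le\frac{k^n}{n!}\sum_a\operatorname{vol}P_a+o(k^n).$$

*Proof.* Choose a $\mathbb C(X)$-basis $\lambda_1,\dots,\lambda_r$ of $V^*$ such that, for every $Z$, all leading principal minors of the matrix $(\lambda_i(e_a))$ are nonzero. A general $GL_r(\mathbb C)$-translate of any basis has this property, since $GL_r(\mathbb C)$ is Zariski dense in $GL_r$ over every extension field.

Suppose that $v\in W_k$ is killed by $\lambda_1,\dots,\lambda_{a-1}$. At $Z$, write $v=\sum c_be_b$. By the condition on minors, $c_1,\dots,c_{a-1}$ are fixed $\widehat K$-linear combinations of $c_a,\dots,c_r$. Therefore so is $\lambda_a(v)$. The slopes decrease and $p_Z$ is nondecreasing, so
$$\operatorname{pol}\lambda_a(v)\le c'+k\operatorname{mult}_ZP_a,$$
with $c'$ independent of $v$ and $k$.

On $U$, the $\lambda_a$ are rational sections of $E^\vee$ with fixed poles. Hence there is an effective divisor $B$, independent of $v$ and $k$, with $\lambda_a(v)\in H^0(X,kP_a+B)$. Filtering $W_k$ by the successive kernels of the $\lambda_a$ gives
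$$\dim W_k\le\sum_ah^0(X,kP_a+B).$$
Restriction to $B$ shows that $h^0(kP_a+B)\le h^0(kP_a)+O(k^{n-1})$. ∎

## 3. Proof of Theorem A

Volume is continuous [Laz, §2.2.C], so we may assume that $t>1$ is rational.

Let $\mathcal M$ be the direct image of $M$ on $X$. It is a holonomic $\mathcal D_X$-module with de Rham cohomology $H^*_{\rm dR}(U,M)$. Let $\Lambda$ be its characteristic cycle, an effective conic $n$-cycle in $T^*X$.

Steps 1–3 bound the Betti numbers by a degree of $\Lambda$. Estimates of this kind are familiar; compare [SFFK]. Step 4 bounds that degree using Lemma 2.

### Step 1: linear sections

Choose successive general hyperplane sections $X=X_0\supset X_1\supset\dots\supset X_n$. They are smooth and non-characteristic. Let $\mathcal M_i$ be the restriction of $\mathcal M$ to $X_i$, and put
$$a_i^m=\dim H_{\rm dR}^{n-i+m}(X_i,\mathcal M_i),\qquad\chi_i=\sum_m(-1)^ma_i^m .$$
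Set these numbers equal to zero for $i>n$.

The shifted de Rham complex of a holonomic module is perverse. The de Rham functor and duality both commute with non-characteristic restriction [HTT, Chapters 2 and 4]. By GAGA and Artin vanishing on $X_i\setminus X_{i+1}$, we obtain the weak Lefschetz relations
$$a_i^{\pm m}=a_{i+1}^{\pm(m-1)}\quad(m\ge2),\qquad a_i^{\pm1}\le a_{i+1}^0. \tag{3}$$
Consequently
$$\chi_i+\chi_{i+1}=a_i^0-a_i^1-a_i^{-1}+a_{i+1}^0\ge a_i^0-a_{i+1}^0 .$$
Summing these inequalities and using (3) again gives
$$h^{n\pm i}(M)\le a_i^0\le\beta_i:=\chi_i+2\sum_{l>i}\chi_l. \tag{4}$$

### Step 2: the index formula

Let $\pi:\mathbf P\to X$ be the bundle of lines in $\Omega_X\oplus\mathcal O$. It compactifies $T^*X$. Put
$$\zeta=c_1(\mathcal O_{\mathbf P}(1)),\qquad Q=\pi^*(\Omega_X\oplus\mathcal O)/\mathcal O_{\mathbf P}(-1).$$
We omit $\pi^*$ from now on. The bundle $Q$ has rank $n$, and $c(Q)=c(\Omega_X)/(1-\zeta)$. Write $\int$ for evaluation of the degree $n$ part of a class on the closure $\overline\Lambda\subset\mathbf P$.

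We use two standard results ([Gi]; [KS, §§9.4–9.5]).

* The Dubson–Kashiwara index theorem identifies $\chi_i$ with the intersection number of the characteristic cycle of $\mathcal M_i$ and the zero section.
* Since $X_i$ is non-characteristic, that cycle is the push-forward of $\Lambda|_{X_i}$ under $T^*X|_{X_i}\to T^*X_i$.

Together they show that $\chi_i$ is the intersection number of $\Lambda$ with the conormal bundle of $X_i$. The closures of these two cycles do not meet at infinity, again because $X_i$ is non-characteristic.

The closure of the conormal bundle is the zero scheme of $\mathcal O(-1)\to\Omega_{X_i}$ on $\mathbf P|_{X_i}$. Its class there is the degree $n-i$ part of $c(\Omega_{X_i})/(1-\zeta)$. Since $c(\Omega_{X_i})=c(\Omega_X)/(1-H)^i$, we get
$$\chi_i=\int c(Q)\Bigl(\frac H{1-H}\Bigr)^i,\qquad \beta_i=\int\frac{c(Q)}{1-2H}\Bigl(\frac H{1-H}\Bigr)^i. \tag{5}$$

### Step 3: positivity

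The bundle $\Omega_X(2H)$ is globally generated, being a quotient of the corresponding bundle on projective space. Hence $G=Q(2H)$ is globally generated. Put
$$\eta=c_1(G)=\zeta+K_X+2nH,\qquad\gamma_l=\int H^lc_{n-l}(G).$$
Schur classes of a globally generated bundle are nonnegative on effective cycles [Fu, Example 12.1.7]. By Pieri's rule, $c_1^m-c_m$ is a nonnegative combination of Schur polynomials. Therefore
$$0\le\gamma_l\le\int H^l\eta^{n-l}. \tag{6}$$

The formula for the top Chern class of a twist gives, for every scalar $u$,
$$\int\frac{c(Q)}{1-uH}=\sum_{l=0}^n(u-2)^l\gamma_l.$$
We also have the identity of formal power series
$$\frac1{1-2H}\Bigl(1+2\sum_{i\ge1}\frac{t^iH^i}{(1-H)^i}\Bigr)=\frac1{1-2H}+\frac{2t}{t-1}\Bigl(\frac1{1-(t+1)H}-\frac1{1-2H}\Bigr).$$
Combine these two formulas with (4), (5) and (6). Since $2t(t-1)^{l-1}\le\binom nl(2t)^l$, we obtain
$$\sum_it^{|n-i|}h^i(M)\le\gamma_0+2t\sum_{l=1}^n(t-1)^{l-1}\gamma_l\le\int(\eta+2tH)^n. \tag{7}$$

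### Step 4: counting sections

Put $A=K_X+2(n+t)H$, so that $\eta+2tH=\zeta+A$. This class is ample, because $\eta$ is globally generated and $\pi$-ample while $H$ is ample on $X$.

Choose a coherent $\mathcal O_X$-submodule $F_0$ that generates $\mathcal M$, and put $F_k=\mathcal D_{\le k}F_0$. The graded module $(\operatorname{gr}\mathcal M)[\varepsilon]$ over $\operatorname{Sym}(T_X\oplus\mathcal O\varepsilon)$ defines a coherent sheaf $\mathcal G$ on $\mathbf P$. Its support cycle is $\overline\Lambda$, because $\varepsilon$ is a nonzerodivisor. For large $k$,
$$R\pi_*\mathcal G(k\zeta)=\bigoplus_{m\le k}\operatorname{gr}_m\mathcal M .$$

Take $k$ large and divisible. Serre vanishing on $\mathbf P$ shows that each $(\operatorname{gr}_m\mathcal M)(kA)$ with $m\le k$ has no higher cohomology. Hence
$$h^0(X,F_k(kA))=\chi\bigl(\mathbf P,\mathcal G(k\zeta+kA)\bigr)=\frac{k^n}{n!}\int(\zeta+A)^n+O(k^{n-1}). \tag{8}$$

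At the generic point of a component $Z$, the functions $\nu_{Z,\sigma}$ are bounded above on $F_0$. A regular vector field there is a combination of $x^{-1}\delta_1,\delta_2,\dots,\delta_n$ with regular coefficients. By Lemma 1, it increases $\nu_{Z,\sigma}$ by at most $1+\sigma$.

Thus $H^0(X,F_k(kA))\subset W_k$, where $W_k$ is defined using $p_Z(\sigma)=1+\sigma$ and a suitable constant $c$. Lemma 2 and (8) give
$$\int(\zeta+A)^n\le\sum_a\operatorname{vol}(A+D+S_a).$$
Together with (7), this proves Theorem A. ∎

## 4. Proof of Theorem B

**Parts 1 and 2.** Every big $\mathbb Q$-divisor $P$ satisfies
$$\operatorname{vol}P\le(\deg P)^n. \tag{9}$$
Indeed, Fujita approximation [Laz, §11.4] writes a birational pull-back of $P$ as an ample class $N$ plus an effective class, with $N^n$ arbitrarily close to $\operatorname{vol}P$. The Khovanskii–Teissier inequality [Laz, §1.6] then gives
$$N^n\,(H^n)^{n-1}\le(N\cdot H^{n-1})^n\le(\deg P)^n .$$

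The divisor $K_X+2nH$ is globally generated, being the determinant of $\Omega_X(2H)$. So all the divisors in Theorem A are big. Taking $t=1$ and using (9), we get
$$h(M)\le\sum_a(\alpha+\deg S_a)^n .$$
The function $x\mapsto(\alpha+x)^n-\alpha^n$ is increasing and superadditive for $x\ge0$. This proves part 1.

For part 2, take $t=s$. Each divisor in Theorem A then has degree at most $s(\alpha+\deg D)$. Apply (9) and divide by $s^{|n-i|}$.

**Part 3, upper bounds.** Put $A_1=K_X+D+(2n+2)H$. On big classes, $\operatorname{vol}^{1/n}$ is superadditive [Laz, §11.4], and hence so is $\operatorname{vol}$. Theorem A gives
$$\mathfrak b(r,mR)\le\operatorname{vol}(rA_1+mR).$$
Under the hypothesis $S_1\le mR$, it gives $h(M)\le r\operatorname{vol}(A_1+mR)$. Divide by $m^n$ and use the continuity of volume.

**Part 3, lower bounds.** We may assume that $\operatorname{vol}R>0$. For an integer $m_0\geq 1$, let $W=H^0(X,m_0R)\subset\mathcal O(U)$. Since $1\in W$, the base locus of this linear system lies in $D$.

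Resolve the base locus by a map $X'\to X$ that is an isomorphism over $U$ and for which $D'=X'\setminus U$ has simple normal crossings. Let $L$ be the moving part. Volume is the upper limit of the normalized moving self-intersection numbers [Laz, Theorem 11.4.11]. So, given $\epsilon>0$, we can choose $m_0$ with
$$L^n\ge m_0^n(\operatorname{vol}R-\epsilon).$$

The span $W^q$ of $q$-fold products of elements of $W$ contains $1$ and defines a base-point-free subsystem of $|qL|$. Take $f\in W^q$ and $\lambda\in\mathbb C$ general. By Bertini's theorem, the member defined by $f-\lambda$ is smooth and transverse to every stratum of $D'$. The logarithmic Gauss–Bonnet formula and adjunction give
$$\chi(f^{-1}(\lambda))=\int_{X'}c\bigl(T_{X'}(-\log D')\bigr)\frac{qL}{1+qL}=(-1)^{n-1}q^nL^n+O(q^{n-1}).$$

The Gauss–Manin complex of $f:U\to\mathbb A^1$ is regular holonomic. By the index formula on curves [De, II.6], twisting it by $e^z$ lowers its Euler characteristic by its alternating generic rank. Thus
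$$\chi_{\rm dR}(U,e^f)=\chi(U)-\chi(f^{-1}(\lambda)),$$
and so $h(e^f)\ge q^nL^n-O(q^{n-1})$.

We also have $\operatorname{Irr}e^f\le qm_0R$. Take $q=\lfloor m/m_0\rfloor$, let $m\to\infty$, and then let $\epsilon\to0$. This proves the first limit. The bundles $(e^f)^{\oplus r}$ prove the second. ∎

## 5. Proof of Theorem C

Fix positive integers $u,w$. Filter the Weyl algebra $\mathcal A_n$ by giving each $z_i$ weight $u$ and each $\partial_i$ weight $w$. The associated graded algebra is a polynomial ring with positive weights.

Let $N$ be a holonomic module with a good filtration $N_k$. The function $\dim N_k$ is nondecreasing and eventually quasi-polynomial. It is $O(k^n)$, by comparison with the usual Bernstein filtration. Hence the limit
$$e_n(N)=\lim_{k\to\infty}\frac{n!\dim N_k}{k^n}$$
exists. As usual, it is independent of the good filtration and additive in short exact sequences. For $n=0$ it equals $\dim N$.

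**Lemma 3.** For every holonomic $\mathcal A_n$-module $N$,
$$\sum_i\frac{\dim H^i_{\rm dR}(N)}{u^{n-i}w^i}\le e_n(N).$$

*Proof.* We use induction on $n$, the case $n=0$ being trivial. Let $N^0$ and $N^1$ be the kernel and cokernel of $\partial_n$ on $N$. They are holonomic $\mathcal A_{n-1}$-modules [HTT, §3.2]. We claim that
$$\frac{e_{n-1}(N^0)}u+\frac{e_{n-1}(N^1)}w\le e_n(N). \tag{10}$$

Let $T\subset N$ be the submodule of elements killed by a power of $\partial_n$. Kashiwara's lemma, after Fourier transform, gives $T=\bigoplus_{m\ge0}z_n^mN^0$. The good filtration $T_k=\bigoplus_m z_n^mN^0_{k-um}$ shows that $e_n(T)=e_{n-1}(N^0)/u$.

The operator $\partial_n$ is surjective on $T$ and injective on $N'=N/T$. In particular, $N^1=N'/\partial_nN'$. Take a good filtration $N'_k$, and let $C_k$ be its image in $N^1$. By injectivity,
$$\dim C_k\le\dim N'_k-\dim N'_{k-w}.$$
The filtration $C_k$ is exhaustive and compatible with that of $\mathcal A_{n-1}$, so it contains a shift of a good filtration. Therefore
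$$\dim N'_k\ge\sum_{m\ge0}\dim C_{k-mw}\ge\frac{e_{n-1}(N^1)}w\cdot\frac{k^n}{n!}-o(k^n).$$
Additivity of $e_n$ now gives (10).

The de Rham complex is the Koszul complex of $\partial_1,\dots,\partial_n$. Hence there are exact sequences
$$H^i_{\rm dR}(N^0)\to H^i_{\rm dR}(N)\to H^{i-1}_{\rm dR}(N^1).$$
The lemma follows from these, the induction hypothesis and (10). ∎

**Proof of (1).** Apply Lemma 3 to $N=\Gamma(\mathbb A^n,E)$. Along the hyperplane at infinity $Z$, take $x=1/z_1$ and $y_j=z_j/z_1$. Then $\operatorname{pol}z_i=1$, and
$$\partial_1=-x\Bigl(\delta_1+\sum_{j\ge2}y_j\delta_j\Bigr),\qquad\partial_j=x\delta_j\quad(j\ge2).$$
So multiplication by $z_i$ increases $\nu_{Z,\sigma}$ by $1$. By Lemma 1, $\partial_i$ increases it by at most $\sigma-1$. An operator of weight at most $k$ therefore increases it by at most $k\,p_Z(\sigma)$, where
$$p_Z(\sigma)=\max\Bigl(\frac1u,\frac{\sigma-1}w\Bigr).$$

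Apply this to a finite set of generators of $N$. Lemma 2, with $X=\mathbb P^n$ and $A=0$, gives $e_n(N)\le\sum_ap_Z(s_a)^n$. Multiplying the inequality of Lemma 3 by $w^n$ proves (1) for $t=w/u$. The general case follows by continuity.

**Proof of (2).** Letting $t\to0$ in (1) gives the case $i=n$. For $i<n$, restrict $M$ to a general affine subspace of dimension $i$. By (3), this does not decrease $h^i$.

It also leaves the slopes unchanged. Indeed, outside a proper closed subset of a polar divisor, the restriction to any transverse curve germ has the generic slopes [An], [Ke]. The case $i=n$, applied to the subspace, now gives (2).

Finally, for integers $s_a\geq 0$, the Künneth formula shows that $\bigoplus_ae^{z_1^{s_a}+\dots+z_i^{s_a}}$ attains equality. ∎

## 6. Proof of Theorem D

Write $\operatorname{lc}$ for the logarithmic conductor at infinity. For a $\overline{\mathbb Q}_\ell$-sheaf, it equals that of the reduction of a lattice, since wild inertia is a pro-$p$ group.

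The role of Lemma 1 is played by the geometric description of the Abbes–Saito filtration ([Sa, §1]; [AS, §§6–7]). In our situation it reads as follows.

Let $\mathbf K$ be a completed algebraic closure of the completion of $k(z_1,\dots,z_n)$ at the hyperplane at infinity. Let $z\in\mathbb A^n(\mathbf K)$ be the tautological point, and put $\|z\|=|z_1|=\dots=|z_n|>1$. For rational $\rho>0$, the logarithmic tubular neighbourhood of $z$ of order $\rho$ is defined, in the coordinates $x,y_j$ of §5, by
$$|x'/x-1|\le|x|^\rho,\qquad|y_j'-y_j|\le|x|^\rho .$$
In affine coordinates, it is the rigid polydisc
$$B_\rho(z)=\{z':\ |z'_i-z_i|\le\|z\|^{1-\rho}\text{ for all }i\}.$$
For a lisse sheaf $\mathcal F$ with finite coefficient field of characteristic $\ell$, the description says that
$$\operatorname{lc}\mathcal F=\inf\{\rho>0:\ \mathcal F\text{ is constant on }B_\rho(z)\}. \tag{11}$$

For a power $q$ of $p$, consider the finite étale cover
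$$\phi_q:\mathbb A^n\to\mathbb A^n,\qquad(\xi_i)\mapsto(\xi_i^q-\xi_i).$$

**Lemma 4.** If $\operatorname{lc}\mathcal L=s$, then $\operatorname{lc}(\phi_q^*\mathcal L)\le q(s-1)_++1$.

*Proof.* We may work with finite coefficients. The map $\phi_q$ extends to a finite endomorphism of $\mathbb P^n$ that pulls the hyperplane at infinity back to $q$ times itself. So we can use the same field $\mathbf K$ for source and target. The tautological points then satisfy $z=\phi_q(\xi)$ and $\|z\|=\|\xi\|^q$.

Let $\rho>\max(s,1)$ be rational, and put $\rho'=q(\rho-1)+1$. The polydiscs $B_{\rho'}(\xi)$ and $B_\rho(z)$ have the same radius, which is less than $1$. The map $\phi_q$ is additive, and $|\epsilon^q-\epsilon|=|\epsilon|$ for $|\epsilon|<1$. Hence it maps the first polydisc into the second.

By (11), $\mathcal L$ is constant on $B_\rho(z)$. So $\phi_q^*\mathcal L$ is constant on $B_{\rho'}(\xi)$, and (11) gives $\operatorname{lc}(\phi_q^*\mathcal L)\le\rho'$. Now let $\rho$ decrease to $\max(s,1)$. ∎

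Fix a nontrivial character $\psi$ of $\mathbb F_p$. For $c\in k^n$, put
$$\mu(c)=h^n_c\bigl(\mathbb A^n,\mathcal L\otimes\mathcal L_\psi(c\cdot z)\bigr),$$
where $h_c^n$ denotes the dimension of compactly supported cohomology. This function takes a constant value $\mu$ on a dense open set. The next lemma is a standard consequence of perversity; compare the degeneration method of [WZ].

**Lemma 5.** We have $\mu(0)\le\mu$.

*Proof.* The Fourier transform $\mathcal P$ of $\mathcal L[n]$ is perverse [Lau, §1.3]. Its lowest cohomology sheaf $\mathcal H=\mathcal H^{-n}(\mathcal P)$ has stalk dimension $\mu(c)$ at $c$.

Let $j$ be the inclusion of a dense open set on which $\mathcal H$ is lisse, and let $\iota$ be the inclusion of the complement. The complement has dimension less than $n$, so perversity gives $\mathcal H^{-n}(\iota^!\mathcal P)=0$. Thus $\mathcal H\to j_*j^*\mathcal H$ is injective. The stalks of the target are spaces of local monodromy invariants, and so have dimension at most $\mu$. ∎

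**Proof of Theorem D.** Decomposing under the Galois group $\mathbb F_q^n$ gives
$$\phi_{q*}\overline{\mathbb Q}_\ell=\bigoplus_{c\in\mathbb F_q^n}\mathcal L_\psi(c\cdot z).$$
A fixed proper closed subset of $\mathbb A^n_k$ contains $O(q^{n-1})$ points of $\mathbb F_q^n$. By the projection formula,
$$h^n_c(\mathbb A^n,\phi_q^*\mathcal L)=\sum_{c\in\mathbb F_q^n}\mu(c)\ge\bigl(q^n-O(q^{n-1})\bigr)\mu .$$

On the other hand, a sheaf and its dual have the same conductor. Poincaré duality, the bound of [HT2] quoted in §1, and Lemma 4 give
$$h^n_c(\mathbb A^n,\phi_q^*\mathcal L)\le r\,b_n\bigl(q(s-1)_++1\bigr).$$

Divide by $q^n$ and let $q\to\infty$. Since $b_n$ is monic of degree $n$, we get $\mu\le r(s-1)_+^n$. By Lemma 5, $h^n_c(\mathbb A^n,\mathcal L)\le r(s-1)_+^n$. Applying this to $\mathcal L^\vee$ and using duality proves the case $i=n$.

Now let $i<n$, and let $Y$ be a general affine hyperplane. By Deligne's weak Lefschetz theorem [Ka, §3.4 and Appendix], the map $H^i(\mathbb A^n,\mathcal L)\to H^i(Y,\mathcal L|_Y)$ is injective. By Hu's semicontinuity theorem [Hu, Theorem 1.5], $\operatorname{lc}(\mathcal L|_Y)\le s$. Induction on $n$ proves the bound.

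For $p\nmid s$, the sheaf $\mathcal L_\psi(z_1^s+\dots+z_i^s)^{\oplus r}$ attains equality. ∎
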